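\documentclass{amsart}
\usepackage[hmargin=3cm,top=3cm,bottom=3cm,includehead]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\newtheorem{Defi}{Definition}
\newtheorem{Thm}{Theorem}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{lem}[Thm]{Lemma}
\newtheorem{Cor}{Corollary}[Thm]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[Thm]

\begin{document}

\title[Sharp large time behaviour of the Landau equation]{Sharp estimates for the large time behaviour of the Landau equation in the Coulomb case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the rate of convergence to equilibrium of every $H$-solution of the spatially homogeneous Landau equation with Coulomb potential, assuming only finite mass, energy and entropy. We first bound the entropy dissipation from below by a weighted relative Fisher information, without any higher moment. We then prove that $H$-solutions satisfy the entropy identity, and that their tails follow the law $\frac{d}{dt}|v|^3=-6$. We deduce that the relative entropy behaves like $\frac12\int f_0(v)\,(|v|^3-6t)_+^{2/3}dv$, up to factors arbitrarily close to $1$ in the amplitude and in the time variable, and up to a remainder $e^{-ct^{2/3}}$ whose exponent $2/3$ is optimal. In particular all solutions converge. A moment of order $\ell>2$ gives the optimal rate $t^{-(\ell-2)/3}$, and a moment $e^{\kappa|v|^s}$ with $0<s<2$ gives the optimal rate $e^{-(\kappa-o(1))(6t)^{s/3}}$.
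\end{abstract}

\maketitle

\section{Introduction}

The effect of Coulomb collisions on the velocity distribution $f=f(t,v)\ge0$, $v\in\R^3$, of a spatially homogeneous plasma is described by the Landau equation
\be\label{landau}
\partial_tf=Q(f,f)=\nabla\cdot\int_{\R^3}a(v-w)\{f(w)\nabla f(v)-f(v)\nabla f(w)\}\,dw,\qquad f(0)=f_0,
\ee
where
$$
a(z)=\frac1{|z|}\Big(\mathrm{Id}-\frac{z\otimes z}{|z|^2}\Big),\qquad b(z):=\operatorname{div}a(z)=-\frac{2z}{|z|^3}.
$$
Note that $a(z)x\cdot y=|z|^{-3}(z\times x)\cdot(z\times y)$. We use throughout the notation
$$
z=v-w,\qquad L=z\times(\nabla_v-\nabla_w),\qquad F=f(v)f(w),\qquad \varphi^\oplus=\varphi(v)+\varphi(w).
$$
The weak form of the operator and the entropy dissipation are then
\be\label{weak}
\la Q(f,f),\varphi\ra=-\frac12\iint\frac{LF\cdot L\varphi^\oplus}{|z|^3},\qquad
D(f)=2\iint\frac{|L\sqrt F|^2}{|z|^3}=\frac12\iint\frac{|LF|^2}{|z|^3F}.
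\ee
Mass, momentum and energy are conserved, and there is no loss of generality in working with \emph{normalized} functions:
$$
f\ge0,\qquad\int f\,dv=1,\qquad\int f\,v\,dv=0,\qquad\int f\,|v|^2dv=3 .
$$
The equilibrium is then $\mu=(2\pi)^{-3/2}e^{-|v|^2/2}$. The relative entropy $H(f|\mu)=\int f\log(f/\mu)$ formally satisfies $\frac{d}{dt}H(f|\mu)=-D(f)$.

\medskip

Global $H$-solutions were constructed by Villani \cite{Vi} for all data with finite mass, energy and entropy, and Desvillettes \cite{D} showed that they are weak solutions in the usual sense. Guillen and Silvestre \cite{GS} proved that smooth, rapidly decaying solutions do not blow up. Global smooth solutions for rougher data with some higher moments are obtained in \cite{Ji2,HJL}. We shall not use this regularity theory.

\medskip

We now recall what is known for large times. Entropy methods were applied to hard potentials in \cite{DV} and to mollified soft potentials in \cite{TV}. The Coulomb case was treated by Carrapatoso, Desvillettes and He \cite{CDH}, whose work is our starting point. They proved that $H(f(t)|\mu)=O(t^{-\beta})$ for $\beta<\frac{2\ell^2-25\ell+57}{9(\ell-2)}$ when $f_0$ has a moment of order $\ell>19/2$. For a moment $e^{\kappa|v|^s}$ with $s\le1/2$, they obtained the rate $\exp(-ct^{s/(3+s)}(\log t)^{-3/(3+s)})$. Their algebraic estimate is the one used in later works such as \cite{DHJ,FW}. Close to equilibrium, Strain and Guo \cite{SG} obtained the rate $e^{-ct^{2/3}}$ in spaces with Gaussian weights, and Carrapatoso and Mischler \cite{CM} treated polynomial and stretched exponential weights. It is deduced in \cite{CM} that, for large data with a moment $e^{\kappa|v|^s}$, $s<1/2$, some weak solution converges in $L^2$ at the rate $e^{-ct^{s/3}}$.

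Two other lines of work are related to ours. For the Boltzmann equation with soft potentials, Carlen, Carvalho and Lu \cite{CCL} showed that the energy tail of the initial datum limits the speed of convergence. For \eqref{landau}, the slowing down of fast particles is classical in plasma physics \cite{Sp}, and the formation of the Maxwellian tail is described by an asymptotic solution in \cite{BGP}.

\medskip

The purpose of this paper is to remove all higher moment assumptions, and to identify the rate of convergence through matching upper and lower bounds. A fast particle loses speed according to $\frac d{dt}|v|^3=-6$. We show that the relative entropy at time $t$ is, to leading order, the kinetic energy which this law leaves in the tail of the initial datum.

\section{Main results}

We write $\la v\ra=(1+|v|^2)^{1/2}$ and
$$
M_\ell(f)=\int f\la v\ra^\ell dv,\qquad N_f(R)=\int_{|v|>R}f\,dv,\qquad W_R(f)=\int_{|v|>R}f|v|^2dv .
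$$
For $\lambda\in\R$ and $p\in\R^3$ we define the weighted relative Fisher information
$$
I_{\lambda,p}(f)=\int f\,\big(|\zeta|^2+|v\times\zeta|^2\big)\la v\ra^{-3}dv,\qquad \zeta=\frac{\nabla f}f+\lambda v-p,
$$
and we set $I(f)=I_{1,0}(f)$. Our first result is an entropy dissipation estimate.

\begin{Thm}\label{thm:entropy}
For each $\bar H>0$ there is $C>0$ such that every normalized $f$ with $H(f|\mu)\le\bar H$ satisfies
\be\label{free}
\inf_{\lambda,p}I_{\lambda,p}(f)\le C\,D(f),
\ee
and, for all $R\ge1$,
\be\label{trunc}
I(f)\le C\,D(f)\int_{|v|\le2R}f\la v\ra^5dv+C\,W_R(f)^2 .
\ee
\end{Thm}

\begin{rem}
Letting $R\to\infty$ in \eqref{trunc} and dropping the term $v\times\zeta$, we recover \cite[Theorem 1]{CDH}. The fifth moment is thus only needed to identify the parameters $\lambda$ and $p$. Taking $R=1$ gives $I(f)\le C(1+D(f))$, as in \cite{D,Ji1}.
\end{rem}

\begin{Cor}\label{cor:small}
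There is an absolute constant $C$ such that $I(f)\le C\big(D(f)+H(f|\mu)^2\big)$ for every normalized $f$ with $H(f|\mu)\le1$.
\end{Cor}

We use the same notion of solution as \cite{Vi,CDH}.

\begin{Defi}
Let $f_0$ be normalized, with $H(f_0|\mu)<\infty$. An $H$-solution of \eqref{landau} is a function $f\in C([0,\infty[;\mathcal D'(\R^3))$ with $f(0)=f_0$ such that, for all $t\ge0$,
\begin{enumerate}[\quad(a)]
\item $f(t)$ is normalized;
\item $H(f(t)|\mu)+\int_0^tD(f(\tau))\,d\tau\le H(f_0|\mu)$;
\item for all $\varphi\in C^1([0,\infty[;C_c^\infty(\R^3))$,
$$\int f(t)\varphi(t)-\int f_0\varphi(0)=\int_0^t\Big(\int f\,\partial_\tau\varphi+\la Q(f,f),\varphi\ra\Big)d\tau.$$
\end{enumerate}
\end{Defi}

For such a solution we write $H(t)=H(f(t)|\mu)$, $D(t)=D(f(t))$ and $N(t,R)=N_{f(t)}(R)$. We associate to the initial datum the function
$$
E(t)=\frac12\int_{\R^3}f_0(v)\,\big(|v|^3-6t\big)_+^{2/3}\,dv ,
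$$
which is nonincreasing and tends to $0$ as $t\to\infty$. Our main result is the following.

\begin{Thm}\label{thm:decay}
Let $\bar H>0$ and $\eps\in]0,1[$. There are $c,\delta,T>0$, depending only on $\bar H$ and $\eps$, such that the following holds for every normalized $f_0$ with $H(f_0|\mu)\le\bar H$ and every $H$-solution with initial datum $f_0$.
\begin{enumerate}[(i)]
\item If $t\ge T$ and $E((1-\eps)t)\le\delta$, hence for all large $t$,
$$H(f(t)|\mu)\le(1+\eps)\,E\big((1-\eps)t\big)+e^{-ct^{2/3}} .$$
\item If $t\ge T$,
$$H(f(t)|\mu)\ge(1-\eps)\,E\big((1+\eps)t\big)-e^{-ct^{2/3}} .$$
\item If $\int f_0e^{\kappa|v|^2}dv<\infty$ for some $\kappa>1/2$, there is $C$, depending on $f_0$, such that $H(f(t)|\mu)\ge e^{-Ct^{2/3}}$ for all large $t$.
\end{enumerate}
\end{Thm}

\begin{Cor}\label{cor:rates}
Every $H$-solution satisfies $H(t)\to0$ as $t\to\infty$. Moreover:
\begin{enumerate}[(a)]
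\item Let $\ell>2$. If $M_\ell(f_0)<\infty$, then $H(t)\le C(1+t)^{-(\ell-2)/3}$ for all $t\ge0$, with $C$ depending only on $\ell$, $\bar H$ and $M_\ell(f_0)$. In addition,
$$M_\ell(f_0)<\infty\iff\int_0^\infty t^{(\ell-5)/3}H(t)\,dt<\infty .$$
\item If $N_{f_0}(R)\sim AR^{-\ell}$ as $R\to\infty$, with $A>0$ and $\ell>2$, then
$$H(t)\sim\frac A3\,\mathrm B\Big(\frac23,\frac{\ell-2}3\Big)\,(6t)^{-(\ell-2)/3},$$
where $\mathrm B$ is Euler's Beta function.
\item Let $0<s<2$ and $\kappa>0$. If $\int f_0e^{\kappa|v|^s}dv<\infty$, then $H(t)\le e^{-(\kappa-o(1))(6t)^{s/3}}$. If $\log N_{f_0}(R)\sim-\kappa R^s$, then $\log H(t)\sim-\kappa(6t)^{s/3}$.
\item If $\int f_0e^{\kappa|v|^2}dv<\infty$ for some $\kappa>0$, then $H(t)\le Ce^{-ct^{2/3}}$. If $\kappa>1/2$, for instance if $f_0$ has compact support, then $e^{-Ct^{2/3}}\le H(t)\le e^{-ct^{2/3}}$ for large $t$.
\end{enumerate}
\end{Cor}

\begin{rem}
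\begin{enumerate}
\item Compared with \cite[Theorem 2]{CDH}, the range $\ell>19/2$ becomes $\ell>2$, the range $s\le1/2$ becomes $s\le2$, and the exponents are improved to the optimal ones. Compared with the large data result of \cite{CM}, which is stated in $L^2$, we cover all solutions and all $s\le2$, and we find the constant in the exponent for $s<2$.
\item The remainder cannot be removed from (i), because of (iii), nor from (ii), because of the example $f_0=\mu$. This example also shows that the threshold $1/2$ in (iii) cannot be lowered. We do not determine the best constants $c$ and $C$ in (d).
\item By Pinsker's inequality $\|f-\mu\|_{L^1}^2\le2H(f|\mu)$, the upper bounds also give convergence in $L^1$.
\end{enumerate}
\end{rem}

Besides Theorem \ref{thm:entropy}, the proof has three ingredients. The first is the entropy identity for all $H$-solutions (Section \ref{sec:id}). It is needed because the definition only compares $H(t)$ with $H(0)$. The second is a two-sided estimate on the transport of the tails (Section \ref{sec:tail}), which also bounds the moments uniformly in time.

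The third concerns the velocities $|v|\le R$. There, a logarithmic Sobolev inequality only gives the relaxation rate $R^{-3}$, which would lead to a remainder $e^{-ct^{2/5}}$. In Section \ref{sec:time} we follow instead the entropy of the mixture $f+K\mu$, where $K$ is large and decreases with time. Lowering $K$ costs only a Hellinger distance, and Hardy's inequality controls this distance at the rate $R^{-1}$.

\section{Entropy dissipation estimate}

We write $h=f/\mu$ and $\psi(h)=h\log h-h+1$, so that $H(f|\mu)=\int\mu\,\psi(h)$. We shall often use
\be\label{young}
(\sqrt h-1)^2\le\psi(h)\le(h-1)^2,\qquad sh\le\psi(h)+e^s-1\quad(s\in\R).
\ee
In particular $f\le\mu\psi(h)+2\mu$. Let $B=\{|v|\le3\}$. In this section constants depend only on $\bar H$.

\begin{lem}\label{lem:nondeg}
Let $f$ be normalized with $H(f|\mu)\le\bar H$, and let $0\le g\le f$ with $\int g\ge1/2$. Then $\int_BgP^2\ge c\|P\|^2$ for every polynomial $P$ of degree at most $2$, where $\|P\|$ is the Euclidean norm of its coefficients.
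\end{lem}

\begin{proof}
We have $\int_Bg\ge1/6$. Let $\|P\|=1$ and $S=B\cap\{|P|\le\delta\}$. The Remez inequality $\sup_B|P|\le(12|B|/|S|)^2\sup_S|P|$ of \cite{BG} gives $|S|\le C\sqrt\delta$. By \eqref{young} with $s=-\log\int_S\mu$, we have $s\int_Sf\le\bar H+1$. Hence $\int_Sg\le1/12$ for a small $\delta=\delta(\bar H)$, and $\int_BgP^2\ge\delta^2/12$.
\end{proof}

The next proof uses the multiplier method of \cite{D,CDH}. We take compactly supported multipliers, and we postpone the computation of the coefficients.

\begin{proof}[Proof of Theorem \ref{thm:entropy}]
We may assume that $D=D(f)$ is finite. Then $\sqrt f\in H^1_{loc}$. Indeed, choose $\phi_k\in C_c^\infty$ with $\int\phi_k\sqrt f=0$ and $\int\phi_k\sqrt f\,w\,dw=e_k$. Testing $L\sqrt F\in L^2_{loc}$ against $\phi_k(w)$ shows that $e_k\times\nabla\sqrt f\in L^2_{loc}$ for $k=1,2,3$.

Set $\xi=\nabla f/f$, $\nu=f\mathbf 1_B/\int_Bf$ and
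$$
q(v,w)=z\times(\xi(v)-\xi(w)),\qquad\mathcal Q(v)=\int|q(v,w)|^2\nu(w)\,dw .
$$
Since $|z|\le4\la v\ra$ for $w\in B$, we have $\int f\mathcal Q\la v\ra^{-3}\le CD$.

\smallskip\noindent{\it Step 1.}
By Lemma \ref{lem:nondeg}, there are affine functions $P_k$ with $\int\nu P_k=0$, $\int\nu P_kw\,dw=e_k$ and $\int\nu P_k^2\le C$. Then $\int q(v,w)P_k(w)\nu(w)\,dw$ is the sum of $-e_k\times\xi(v)$ and of an affine function of $v$. Since $\sum_ke_k\times(e_k\times\xi)=-2\xi$, there are a matrix $A$ and a vector $p$ such that
$$
|\xi(v)-Av-p|^2\le C\mathcal Q(v).
$$
Inserting this in the definition of $q$ gives $\iint|z\times Az|^2\nu(v)\nu(w)\le CD$. For fixed $w$, the quadratic part of $v\mapsto z\times Az$ is $v\times Av$, which vanishes identically only if $A$ is a multiple of the identity. Lemma \ref{lem:nondeg} therefore gives $|A+\lambda\,\mathrm{Id}|^2\le CD$, with $\lambda=-\frac13\operatorname{tr}A$.

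Thus $\zeta=\xi+\lambda v-p$ satisfies $|\zeta|^2\le C\mathcal Q+CD|v|^2$, and in particular $\int\nu|\zeta|^2\le CD$. Since $q=z\times(\zeta(v)-\zeta(w))$, we also have
$$
|v\times\zeta(v)|^2\le2\int|z\times\zeta(v)|^2\nu(w)\,dw+18|\zeta(v)|^2\le C\mathcal Q(v)+CD\la v\ra^2 .
$$
Integrating against $f\la v\ra^{-3}$ yields $I_{\lambda,p}(f)\le CD$, which is \eqref{free}.

\smallskip\noindent{\it Step 2.}
Let $\chi_R=\chi(\cdot/R)$, where $\chi$ is smooth and $\mathbf 1_{|v|\le1}\le\chi\le\mathbf 1_{|v|\le2}$. For a smooth vector field $X$,
$$
\int f\chi_R\,\zeta\cdot X=\int f\chi_R\,(\lambda v-p)\cdot X-\int f\operatorname{div}(\chi_RX).
$$
With $R=3$ and $X=\lambda v-p$, Lemma \ref{lem:nondeg} gives $|\lambda|+|p|\le C(1+\sqrt D)$. With $R\ge1$ and $X=v$ or $X=e_k$, the right-hand side equals $3(\lambda-1)$ or $-p_k$, up to an error at most
$$C(1+|\lambda|+|p|)W_R(f)\le CW_R(f)+C\sqrt D.$$
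By the Cauchy--Schwarz inequality, the square of the left-hand side is at most $CD\int_{|v|\le2R}f\la v\ra^5$. This last integral is at least $1/4$. Hence $|\lambda-1|^2+|p|^2$ is bounded by the right-hand side of \eqref{trunc}. We conclude with $I(f)\le2I_{\lambda,p}(f)+C(|\lambda-1|^2+|p|^2)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:small}]
Let $H=H(f|\mu)\in]0,1]$ and $R^2=1+5\log(1/H)$. By \eqref{young} with $s=|v|^2/4$, we have $W_R(f)\le4H+Ce^{-R^2/5}\le CH$. Moreover $\int_{|v|\le2R}f\la v\ra^5\le C+CR^5H\le C$. We apply \eqref{trunc}.
\end{proof}

\section{Entropy identity}\label{sec:id}

For $K\ge0$ we set $g=f+K\mu$, $G=g(v)g(w)$, and
$$
\psi_K(h)=(1+K)\,\psi\Big(\frac{h+K}{1+K}\Big),\qquad H_K(f)=\int\mu\,\psi_K(h),\qquad D_K(f)=\frac12\iint\frac{LF\cdot L\log G}{|z|^3}.
$$
By convexity, $0\le\psi_K\le\psi$.

\begin{Prop}\label{prop:id}
Let $f$ be an $H$-solution. Then $H(t_2)+\int_{t_1}^{t_2}D(\tau)\,d\tau=H(t_1)$ for all $0\le t_1\le t_2$. Moreover, if $K$ is a positive $C^1$ function on $[t_1,t_2]$, then $t\mapsto H_{K(t)}(f(t))$ is absolutely continuous and
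\be\label{chain}
\frac d{dt}H_K(f)=-D_K(f)+\dot K\int\mu\log\frac{h+K}{1+K}.
\ee
\end{Prop}

Chain rules for the entropy appear in the gradient flow approach to the Landau equation \cite{CDDW,DH}. As in \cite{DH}, we use a Gaussian mollifier, which commutes with $L$, together with a positive lower bound. Lemma \ref{lem:moll} below lets us pass to the limit in the Coulomb case with no further assumption on the solution.

We begin with three observations. First, by splitting the integral at $|z|=\la v\ra/2$, we get
\be\label{amu}
\int\mu(w)\frac{|z\times x|^2}{|z|^3}\,dw\le C\la v\ra^{-3}(|x|^2+|v\times x|^2)\qquad(x\in\R^3).
\ee
The map $G\mapsto|LG|^2/G$ is subadditive, $L(\mu(v)\mu(w))=0$, and $L\log(f(v)\mu(w))=z\times(\nabla f/f+v)$. Therefore, by Theorem \ref{thm:entropy},
\be\label{Dg}
D(g)\le D(f)+CK\,I(f)\le C(1+K)(1+D(f)).
\ee

Second, if $|\nabla\varphi|+|\nabla^2\varphi|\le A\la v\ra$, then $|L\varphi^\oplus|\le CA\min(|z|,|z|^2)(\la v\ra+\la w\ra)$. The integral defining $\la Q(f,f),\varphi\ra$ thus converges absolutely, and is at most $CA\sqrt{D(f)}$. By dominated convergence, the weak formulation extends to test functions in $W^{2,\infty}$.

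Third, let $\gamma_\delta$ be the centred Gaussian of covariance $\delta^2\mathrm{Id}$, on $\R^3$ or on $\R^6$, and let $g_\delta=\gamma_\delta*g$. Let $\pi_y$ be the probability measure $\gamma_\delta(y-x)g(x)dx/g_\delta(y)$. Two applications of Jensen's inequality, as in \cite{PW}, give
$$
\int\frac{|x-y|^2}{2\delta^2}\,d\pi_y(x)\le\log\frac{(1+K)(2\pi\delta^2)^{-3/2}}{g_\delta(y)}\le\frac{|y|^2+3}{2\delta^2}.
$$
Since $\nabla\log g_\delta(y)=\delta^{-2}\int(x-y)\,d\pi_y$, we obtain
\be\label{logs}
|\nabla\log g_\delta|\le2\delta^{-2}\la v\ra,\qquad|\log g_\delta|\le C_{\delta,K}\la v\ra^2 .
\ee

\begin{lem}\label{lem:moll}
Let $\varphi_\delta=\gamma_\delta*\log g_\delta$. There is an absolute constant $C$ such that, for all $\delta>0$,
$$
\iint|z|^{-3}\,G\,|L\varphi_\delta^\oplus|^2\le C\,D(g).
$$
\end{lem}

\begin{proof}
Write $x=(v,w)\in\R^6$ and $G_\delta=\gamma_\delta*G=g_\delta(v)g_\delta(w)$. The components of $L$ generate rotations of $\R^6$, so they commute with convolution by $\gamma_\delta$. Hence
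$$
U:=L\varphi_\delta^\oplus=\gamma_\delta*V,\qquad V:=L\log G_\delta=\frac{\gamma_\delta*(LG)}{G_\delta}.
$$
Let $\omega(x)=e^{2|x|/\delta}\gamma_\delta(x)$. The integral $\int\omega^2/\gamma_\delta$ is finite and independent of $\delta$. By the Cauchy--Schwarz inequality, for any $\phi\ge0$,
\be\label{two}
\int G\,(\omega*\phi)^2\le C\int G_\delta\,\phi^2,\qquad\int\frac{(\omega*(G\phi))^2}{G_\delta}\le C\int G\,\phi^2 .
\ee
The function $r(x)=|v-w|+\delta$ satisfies $r(x)\le(1+\sqrt2|x-y|/\delta)\,r(y)$ for all $x,y$. With $\phi=|z|^{-3/2}|LG|/G$, it follows that
\be\label{Vb}
r^{-3/2}|V|\le C\,\frac{\omega*(G\phi)}{G_\delta}.
\ee
We claim that
\be\label{Ub}
|z|^{-3/2}|U|\le C\,\omega*(r^{-3/2}|V|).
\ee
For $|z|\ge\delta$ this follows from the same property of $r$. Let $|z|<\delta$. The function $U=z\times(\nabla\varphi_\delta(v)-\nabla\varphi_\delta(w))$ vanishes to second order on $\{v=w\}$, so that
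$$|U(x)|\le C|z|^2\sup_{|x'-x|\le\delta}|\nabla^2U(x')|.$$
For such $x'$, and with $n=|x-y|/\delta$, we have $|\nabla^2\gamma_\delta(x'-y)|\le C\delta^{-2}(1+n)^2e^n\gamma_\delta(x-y)$. Since $|z|^{1/2}\delta^{-2}\le\delta^{-3/2}\le C(1+n)^{3/2}r(y)^{-3/2}$, we obtain \eqref{Ub}.

We now apply successively \eqref{Ub}, the first inequality of \eqref{two}, \eqref{Vb}, and the second inequality of \eqref{two}. This gives $\int G|z|^{-3}|U|^2\le C\int G\phi^2=2C\,D(g)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:id}]
Testing the equation with $\gamma_\delta(y-\cdot)$ shows that $t\mapsto g_\delta(t,y)$ is absolutely continuous, with derivative bounded by $C_\delta(1+\sqrt{D(t)})$. We differentiate $\int\chi_R\,g_\delta\log g_\delta$ and let $R\to\infty$. By \eqref{logs}, the gradient and the Hessian of $\gamma_\delta*(\chi_R(1+\log g_\delta))$ are $O(\la v\ra)$ uniformly in $R$. Dominated convergence thus gives
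\be\label{moll}
\Big[\int g_\delta\log g_\delta\Big]_{t_1}^{t_2}=\int_{t_1}^{t_2}\Big(-\frac12\iint\frac{LF\cdot L\varphi_\delta^\oplus}{|z|^3}+\dot K\int(\gamma_\delta*\mu)(1+\log g_\delta)\Big)dt .
\ee
We let $\delta\to0$. The left-hand side converges to $[\int g\log g]_{t_1}^{t_2}$, by Jensen's inequality and Fatou's lemma. The last integral in $v$ is bounded and converges to $\int\mu(1+\log g)$, because $-C\la v\ra^2\le\log g_\delta\le g_\delta$ and $g_\delta\to g$ in $L^1$.

Fix $t$ with $D(t)<\infty$. Then $\la v\ra^{-3/2}\nabla g\in L^1$, and $g_\delta$ is locally bounded below, uniformly in $\delta$. Hence $\nabla\log g_\delta\to\nabla\log g$ in $L^1_{loc}$. By \eqref{logs}, $\nabla\varphi_\delta$ has the same limit in $L^1_{loc}$. Since $F\le G$, Lemma \ref{lem:moll} and \eqref{Dg} show that $L\varphi_\delta^\oplus$ is bounded in $L^2(|z|^{-3}F\,dv\,dw)$. It therefore converges weakly in this space to $L\log G$. The double integral in \eqref{moll} thus converges to $2D_K(f)$, and it is dominated by $C(1+D(t))$, which is integrable. Since
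$$H_K(f)=\int g\log g-(1+K)\int\mu\log\mu-(1+K)\log(1+K),$$
we obtain \eqref{chain}.

Finally we take $K$ constant and let $K\to0$. Then $H_K(f)\to H(f|\mu)$ by dominated convergence. Moreover $L\log G\to L\log F$ a.e.\ on $\{F>0\}$, with the bound \eqref{Dg}. As above, $D_K(f)\to D(f)$, with domination by $C(1+D(t))$.
\end{proof}

In particular $H(t)$ is nonincreasing, and $f(t_1+\cdot)$ is an $H$-solution for every $t_1\ge0$.

\section{Tail and moment estimates}\label{sec:tail}

\begin{Prop}\label{prop:tail}
Let $\eps\in]0,1/2]$. There are $c,\rho_0>0$, depending only on $\eps$ and $\bar H$, such that the following holds for every $H$-solution with $H(0)\le\bar H$. Let $t_1,t\ge0$, $\rho\ge\rho_0$ and $\Gamma=(\rho^3+6t)^{1/3}$. Then
\be\label{U}
N(t_1+t,\rho)\le(1+\eps)N\big(t_1,(1-\eps)\Gamma\big)+e^{-c\rho^2}\big(H(t_1)+e^{-(1-\eps)\rho^2/2}\big).
\ee
If moreover $\rho^3\ge\eps t$, then
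\be\label{Low}
N(t_1+t,\rho)\ge(1-\eps)N\big(t_1,(1+\eps)\Gamma\big)-e^{-c\rho^2}.
\ee
\end{Prop}

Integrating \eqref{U} in $\rho$ gives at once the following bounds, which replace the linearly growing ones of \cite{CDH}. For smooth data with Gaussian decay, uniform bounds are also noted in \cite{FW}.

\begin{Cor}
For $\ell>2$, we have $\sup_{t\ge0}M_\ell(f(t))\le C(\ell,\bar H)M_\ell(f_0)$. If $\int f_0e^{\kappa|v|^s}<\infty$ with $0<s<2$, then $\sup_{t\ge0}\int f(t)e^{\kappa'|v|^s}<\infty$ for all $\kappa'<\kappa$.
\end{Cor}

We test the equation with a moving step function. Let $0<\sigma\le1/10$ and $\Lambda\ge2/\sigma$. Set $P(s)=Z^{-1}e^{-\Lambda|s-1|}$, and define $\Psi$ by
$$
\Psi'=\big(P-P(1+\sigma)\big)_+,\qquad\Psi=0\ \text{ on }]-\infty,1-\sigma],\qquad\Psi=1\ \text{ on }[1+\sigma,\infty[ .
$$
This forces $Z=\frac2\Lambda(1-(1+\sigma\Lambda)e^{-\sigma\Lambda})\in[1/\Lambda,2/\Lambda]$. With $\omega=\Lambda e^{-\sigma\Lambda}$, direct computation gives
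\be\label{psi}
\begin{gathered}
\Psi'\le P\le\Psi'+\omega,\qquad P\le2\Lambda(\Psi+\omega),\qquad|\Psi''|\le\Lambda P,\\
|\Psi'(s)-\Psi'(s_*)|\le\min(1,\Lambda|s-s_*|)\max(P(s),P(s_*)).
\end{gathered}
\ee

\begin{lem}\label{lem:drift}
There are an absolute constant $C$ and a constant $A_\sigma\ge1$, depending only on $\sigma$, with the following property. Let $f$ be normalized with $D(f)<\infty$, let $\rho\ge A_\sigma$, and assume that $m:=N_f((1-2\sigma)\rho)$ satisfies $A_\sigma\Lambda^4m\le1$. Set
$$\varphi(v)=\Psi(|v|^2/\rho^2),\qquad X=\int f\,\Psi'(|v|^2/\rho^2)\,dv,\qquad\vartheta=C\sigma+A_\sigma\Lambda\rho^{-2}.$$
Then
$$
\big|\la Q(f,f),\varphi\ra+4\rho^{-3}X\big|\le\vartheta\rho^{-3}(X+\omega m)+\sigma D(f)\Big(\int f\varphi+\omega m\Big).
$$
\end{lem}

\begin{proof}
We write $\Psi',\Psi'',P$ for the values at $s=|v|^2/\rho^2$, and we add a star for the values at $|w|^2/\rho^2$. We call $\{|s-1|\le\sigma\}$ the layer, and we set $\mathcal T=\{|v|>(1-2\sigma)\rho\}$ and $Y=\int_{\mathcal T}fP$. By \eqref{psi}, it is enough to prove the estimate with the right-hand side
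$$\vartheta\rho^{-3}Y+\frac\sigma{2\Lambda}D(f)\,Y.$$

As in \cite{CDH}, we split \eqref{weak} with a radial cutoff $\chi(z)$, equal to $1$ for $|z|\le d/2$ and to $0$ for $|z|\ge d$. We take $d=c_0\sigma^2\rho\Lambda^{-3}$, where $c_0\le1$ is a small absolute constant. Since $L$ annihilates functions of $|z|$, an integration by parts turns the part containing $1-\chi$ into $\iint(1-\chi)F\,k$, where
$$
k(v,w)=a(z):\nabla^2\varphi(v)+2b(z)\cdot\nabla\varphi(v)=\frac4{\rho^2|z|^3}\Big\{\Psi'\,(|w|^2-|v|^2)+\Psi''\,\frac{|v\times w|^2}{\rho^2}\Big\}.
$$
This kernel vanishes unless $v$ is in the layer.

\smallskip\noindent{\it Step 1: $w\notin\mathcal T$.}
For $v$ in the layer we have $|w|\le(1-\sigma)|v|$ and $\chi=0$. Moreover
$$
\Big|\frac{|v|^2-|w|^2}{|z|^3}-\frac1{|v|}\Big|\le C_\sigma\frac{|w|}{\rho^2},\qquad\frac{|v\times w|^2}{|z|^3}\le C_\sigma\frac{|w|^2}\rho .
$$
These pairs thus contribute $-4\rho^{-3}X$, up to an error at most
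$$(C\sigma+Cm+C_\sigma\rho^{-1}+C_\sigma\Lambda\rho^{-2})\rho^{-3}Y.$$
If $A_\sigma$ is large, the second and third terms in the bracket are at most $\sigma$.

\smallskip\noindent{\it Step 2: $v,w\in\mathcal T$ and $|z|\ge d/2$.}
We symmetrize:
$$
k(v,w)+k(w,v)=\frac4{\rho^2|z|^3}\Big\{-(\Psi'-\Psi'_*)(|v|^2-|w|^2)+(\Psi''+\Psi''_*)\frac{|v\times w|^2}{\rho^2}\Big\}.
$$
The braces vanish unless one of the two velocities, say $v$, is in the layer. In that case $|v\times w|\le2\rho|z|$. We also have $\big||v|^2-|w|^2\big|\le6\rho|z|$ if $|w|\le4\rho$, and $\big||v|^2-|w|^2\big|\le4|z|^2$ otherwise. By \eqref{psi}, the braces are at most $C\Lambda(P+P_*)|z|^2$ in absolute value. The contribution of these pairs is therefore bounded by
$$
\frac{C\Lambda mY}{\rho^2d}=\frac{C\Lambda^4m}{c_0\sigma^2}\,\rho^{-3}Y\le\sigma\rho^{-3}Y,
$$
provided that $A_\sigma$ is large.

\smallskip\noindent{\it Step 3: $|z|\le d$.}
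We have $|L\varphi^\oplus|=2\rho^{-2}|\Psi'-\Psi'_*||v\times w|$. Since $d\le\rho/\Lambda\le\sigma\rho/2$, this vanishes unless both velocities are in $\mathcal T\cap\{|v|\le2\rho\}$, and then $P$ and $P_*$ are comparable. Thus $|L\varphi^\oplus|^2\le C\Lambda^2\rho^{-4}|z|^4PP_*$. By the Cauchy--Schwarz inequality, the part of \eqref{weak} containing $\chi$ is at most
$$
C\Lambda\rho^{-2}\sqrt{d\,D(f)}\;Y\le\sigma\rho^{-3}Y+\frac{C\Lambda^2d}{\sigma\rho}D(f)Y\le\sigma\rho^{-3}Y+\frac\sigma{2\Lambda}D(f)Y,
$$
if $c_0$ is small.
\end{proof}

We apply this lemma to an $H$-solution on $[0,t]$, with a moving radius
$$
\rho(\tau)^3=\bar\rho^{\,3}+\beta(t-\tau).
$$
Let $M(\tau)=\int f(\tau)\Psi(|v|^2/\rho(\tau)^2)\,dv$ and $m(\tau)=N(\tau,(1-2\sigma)\rho(\tau))$. Then
\be\label{sand}
N(\tau,(1+\sigma)\rho(\tau))\le M(\tau)\le N(\tau,(1-\sigma)\rho(\tau)).
\ee
The time derivative of the test function is $\frac23\beta\rho(\tau)^{-3}s\Psi'(s)$. Suppose that $\rho(\tau)\ge A_\sigma$ and $A_\sigma\Lambda^4m(\tau)\le1$. With either choice of sign, we obtain
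\be\label{ode}
\pm\dot M\le\sigma DM+\omega m\,(\vartheta\rho(\tau)^{-3}+D)\qquad\text{if }\ \pm\Big(4-\frac23\beta s\Big)\ge\vartheta\ \text{ for }|s-1|\le\sigma .
\ee

\begin{proof}[Proof of Proposition \ref{prop:tail}]
By Proposition \ref{prop:id} we may assume that $t_1=0$. We take $\sigma$ small in terms of $\eps$ and $\bar H$, and then $\rho_0$ large. The parameter $\bar\rho$ will always lie in $[\rho/2,2\rho]$.

\smallskip\noindent{\it Step 1.}
Call $\Lambda$ admissible if $2/\sigma\le\Lambda\le\sigma\rho^2/(4A_\sigma)$ and $A_\sigma\Lambda^4m(\tau)\le1$ on $[0,t]$. Then $\vartheta\le C\sigma$. For a suitable absolute constant $C_0$, \eqref{ode} holds with the sign $+$ for $\beta=\beta_-:=6(1-C_0\sigma)$, and with the sign $-$ for $\beta=\beta_+:=6(1+C_0\sigma)$. Since $\int_0^\infty D\le\bar H$, Gronwall's lemma gives
\be\label{gron}
M(t)\le e^{\sigma\bar H}(M(0)+\mathcal R)\quad(\beta=\beta_-),\qquad M(t)\ge e^{-\sigma\bar H}M(0)-\mathcal R\quad(\beta=\beta_+).
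\ee
Here, with $\bar m=\sup_{[0,t]}m$, and using $m(\tau)\le5\rho(\tau)^{-2}$,
$$
\mathcal R\le C\omega\Big(\int_{\bar\rho}^\infty\min(\bar m,5r^{-2})\frac{dr}r+\bar H\bar m\Big)\le C\omega\rho^2(\bar m+e^{-\rho^2}).
$$
The last inequality follows by splitting the integral at $r=e^{\rho^2}$.

\smallskip\noindent{\it Step 2.}
Since $m(\tau)\le20\rho^{-2}$, the choice $\Lambda=\rho^{1/3}$ is always admissible. We use \eqref{sand} and \eqref{gron} with $\bar\rho=\rho/(1+\sigma)$ and with $\bar\rho=\rho/(1-\sigma)$. For an absolute constant $C_1$, all $t\ge0$ and all large $\rho$, we get
\be\label{first}
e^{-\sigma\bar H}N(0,(1+C_1\sigma)\Gamma)-\rho^{-20}\le N(t,\rho)\le e^{\sigma\bar H}N(0,(1-C_1\sigma)\Gamma)+\rho^{-20}.
\ee

\smallskip\noindent{\it Step 3: proof of \eqref{U}.}
If $N(0,(1-\eps)\Gamma)\ge\rho^{-10}$, then \eqref{U} follows from \eqref{first}. Otherwise, take $\bar\rho=\rho/(1+\sigma)$ and $\beta=\beta_-$. For $r=(1-2\sigma)\rho(\tau)$ we have
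$$(1-C_1\sigma)(r^3+6\tau)^{1/3}\ge(1-\eps)\Gamma.$$
Applying \eqref{first} at time $\tau$ and radius $r$ gives $m(\tau)\le C\rho^{-10}$. Hence $\Lambda=\sigma\rho^2/(4A_\sigma)$ is admissible, and for this choice $\omega\le e^{-c\rho^2}$. Moreover, by \eqref{young},
$$\bar m\le H(0)+2N_\mu((1-3\sigma)\rho)\le H(0)+e^{-(1-\eps)\rho^2/2}.$$
Now \eqref{U} follows from \eqref{sand} and \eqref{gron}.

\smallskip\noindent{\it Step 4: proof of \eqref{Low}.}
If $N(0,(1+C_1\sigma)\Gamma)\ge\rho^{-10}$, we use \eqref{first}. Otherwise, take $\bar\rho=(1+\sqrt\sigma)\rho$ and $\beta=\beta_+$. Since $\Gamma^3\le7\rho^3/\eps$, the radius $r=(1-2\sigma)\rho(\tau)$ satisfies
$$
r^3+6\tau\ge(1-2\sigma)^3\big(1+\eps\sqrt\sigma/3\big)\Gamma^3\ge\Big(\frac{1+C_1\sigma}{1-C_1\sigma}\Big)^3\Gamma^3,
$$
for $\sigma$ small. As in Step 3, \eqref{first} gives $m(\tau)\le C\rho^{-10}$, so that $\Lambda=\sigma\rho^2/(4A_\sigma)$ is admissible. We conclude with \eqref{sand} and \eqref{gron}.
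\end{proof}

The next lemma says that a Maxwellian tail needs a time of order $\rho^3$ to build up at speed $\rho$.

\begin{lem}\label{lem:light}
Assume that $\int f_0e^{\kappa|v|^2}<\infty$ with $\kappa>1/2$. There is $B_0>0$ such that $N(t,\rho)\le\frac12e^{-\rho^2/2}$ whenever $\rho^3\ge B_0(1+t)$.
\end{lem}

\begin{proof}
Fix $\sigma\le1/10$ with $\kappa(1-3\sigma)^2>1/2$, and take $\bar\rho=\rho/(1+\sigma)$ and $\Lambda=\rho^2/\sigma$. As long as $\rho(\tau)\ge(1-\sigma)\bar\rho$, we have $\vartheta\le\vartheta_0$, where $\vartheta_0$ depends only on $\sigma$. Choose $\beta=-2\vartheta_0$. If $B_0$ is large, then $\rho(\tau)\ge(1-\sigma)\bar\rho$ on $[0,t]$, and \eqref{U} gives $m(\tau)\le Ce^{-c\rho^2}$. Thus \eqref{ode} holds with the sign $+$, and
$$
N(t,\rho)\le M(t)\le C(M(0)+\omega)\le C\big(e^{-\kappa(1-3\sigma)^2\rho^2}+\rho^2e^{-\rho^2}\big)\le\tfrac12e^{-\rho^2/2}.\qedhere
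$$
\end{proof}

\section{Large time behaviour}\label{sec:time}

We start with three functional inequalities for a normalized $f$ with finite entropy and $D(f)<\infty$. Their constants are absolute. For $K\ge0$ we set
$$
\theta=\frac1{1+K},\qquad u_K=\sqrt{h+K}-\sqrt{1+K},\qquad S_K=\int\mu\,u_K^2,\qquad J_K=\int\mu\,|\nabla u_K|^2\la v\ra^{-3}.
$$
We abbreviate $H=H(f|\mu)$ and $I=I(f)$. Observe that $u_K^2\le|h-1|$ and $u_K^2\le u_0^2\le\psi(h)$. Hence $S_K\le\min(2,H)$. Also $J_K\le J_0\le I/4$.

\begin{lem}\label{lem:hardy}
For $K\ge0$, $1\le p\le3$ and $R\ge1$,
$$
\|\mu u_K^2\la v\ra^{-1}\|_{L^1}+\|\mu u_K^2\la v\ra^{-3}\|_{L^p}\le CJ_K,\qquad S_K\le CRJ_K+N_f(R)+N_\mu(R).
$$
\end{lem}

\begin{proof}
Write $u=u_K$ and $\nu=\mu\la v\ra^{-3}$. Since $\operatorname{div}(\nu v)\le(3-|v|^2)\nu$, an integration by parts gives the Hardy inequality
$$\int\nu|v|^2\phi^2\le C\int\nu(|\nabla\phi|^2+\phi^2).$$
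As noted in \cite{CDH}, $-\nabla^2\log\nu\ge\frac58\mathrm{Id}$. By the Bakry--\'Emery criterion \cite{BE}, $\nu$ satisfies a Poincar\'e inequality. Together, these facts give $\int\mu(u-\alpha)^2\la v\ra^{-1}\le CJ_K$, where $\alpha$ is the mean of $u$ for $\nu$. Let $\bar u=\int\mu u$. Then $|\bar u-\alpha|^2\le CJ_K$ by the Cauchy--Schwarz inequality, so we may replace $\alpha$ by $\bar u$.

Let $V=\int\mu(u-\bar u)^2\le2$. Since $\int\mu(h+K)=1+K$,
$$V=1+K-\Big(\int\mu\sqrt{h+K}\Big)^2=|\bar u|\Big(\sqrt{1+K}+\int\mu\sqrt{h+K}\Big)\ge|\bar u|.$$
As $\int\mu(u-\bar u)^2\la v\ra^2\le C$, H\"older's inequality gives $V\le CJ_K^{2/3}$. Hence $\bar u^2\le CV^{3/2}\le CJ_K$, and $\int\mu u^2\la v\ra^{-1}\le CJ_K$.

It follows that $\|\sqrt\nu\,u\|_{H^1}^2\le CJ_K$, and Sobolev's inequality gives the $L^p$ bounds. The bound on $S_K$ follows by using $u^2\le h+1$ for $|v|>R$.
\end{proof}

\begin{lem}\label{lem:static}
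For $K\ge0$ and $\rho\ge1$,
\begin{align}
H&\le H_K+C(1+K)S_K,\label{back}\\
H_K&\le C\theta\rho^6\big(I+e^{\rho^2/2}I^2\big)+CI^2+\Big(\frac12+\frac C\rho\Big)W_\rho(f)+CN_\mu(\rho).\label{init}
\end{align}
For $K\ge1$,
\be\label{cost}
0\le\int_1^h\frac{s-1}{s+K}\,ds\le Cu_K^2,\qquad-(1+K)\int\mu\log\frac{h+K}{1+K}\le CS_K .
\ee
\end{lem}

\begin{proof}
If $h\le2K+2$, then $\psi(h)\le(h-1)^2\le8(1+K)u_K^2$. If $h\ge2K+2$, then $u_K^2\ge ch$. In that case $\psi(h)-\psi_K(h)\le Kh$, because $\psi'-\psi_K'\le\log(1+K)$. This proves \eqref{back}.

For $|v|\le\rho$ we use $\psi_K(h)\le\theta(h-1)^2\le8\theta(u_0^2+u_0^4)$. Lemma \ref{lem:hardy}, with $K=0$ and $p=2$, then gives the first term of \eqref{init}. For $|v|>\rho$ we use $\log f\le f\la v\ra^{-6}+6\log\la v\ra$ and $f\le2\mu+2\mu u_0^2$, so that
$$
\mu\psi_K(h)\le\mu\psi(h)\le f\Big(\frac{|v|^2}2+C\log\la v\ra\Big)+C\mu+8\big(\mu u_0^2\la v\ra^{-3}\big)^2 .
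$$
By Lemma \ref{lem:hardy} again, this gives the remaining terms.

Finally let $K\ge1$ and $x=\frac{h+K}{1+K}\ge\frac12$. Then
$$\int_1^h\frac{s-1}{s+K}\,ds=(1+K)(x-1-\log x)\le C(1+K)(\sqrt x-1)^2=Cu_K^2.$$
Since $\int\mu(x-1)=0$, both parts of \eqref{cost} follow.
\end{proof}

\begin{lem}\label{lem:prod}
There is an absolute constant $\delta_0>0$ such that, if $K\ge1$ and $KH\le\delta_0$, then
$$D_K(f)\ge cJ_K-C\theta I .$$
\end{lem}

\begin{proof}
A star denotes the value at $w$. Set $x=z\times\nabla h(v)$, $y=z\times\nabla h(w)$ and $\Delta=h_*x-hy$. Then
$$
LF=\mu\mu_*\Delta,\qquad L\log G=\frac{\Delta+K(x-y)}{(h+K)(h_*+K)}.
$$
We discard the term $|\Delta|^2$ in $D_K$. Exchanging $v$ and $w$ turns $\Delta\cdot x$ into $-\Delta\cdot y$. Therefore
$$
D_K(f)\ge\iint\frac{K\mu\mu_*\,(h_*|x|^2-h\,x\cdot y)}{|z|^3(h+K)(h_*+K)}=:A_1-A_2 .
$$
All these integrals converge absolutely, by \eqref{amu} and the finiteness of $D(f)$ and $I$.

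\smallskip\noindent{\it Estimate of $A_1$.}
We have $\mu\frac{Kh}{h+K}\ge\frac12\min(f,\mu)$, and $\int\min(f,\mu)\ge1/2$ by Pinsker's inequality. We apply Lemma \ref{lem:nondeg} to the components of the affine map $w\mapsto(v-w)\times e$. This gives
$$\int\min(f_*,\mu_*)\,|z|^{-3}|z\times e|^2dw\ge c\la v\ra^{-3}|e|^2\qquad(e\in\R^3).$$
Hence $A_1\ge cJ_K$.

\smallskip\noindent{\it Estimate of $A_2$.}
Let $\Theta(h)=\int_1^h\frac{s}{s+K}ds$ and $q=\mu\Theta(h)$. Exchanging $v$ and $w$, and then integrating by parts in $w$, we obtain
$$
A_2=\int\mu\frac{K\nabla h}{h+K}\cdot\mathcal B\,dv,\qquad\mathcal B(v)=a*(\mu\nabla\Theta(h))=\int\big(b(z)+a(z)v\big)q(w)\,dw .
$$
Here we used $a(z)w=a(z)v$. There is no boundary term, since $|q|\le f+\mu$ and $\la v\ra^{-1}\mu\nabla h\in L^1$.

The kernel of $\mathcal B$ is at most $C\la v\ra^2\la w\ra^{-1}$ for $|z|\ge1$, and at most $C\la v\ra|z|^{-2}$ for $|z|\le1$. Convolution with $|z|^{-2}$ maps $L^{6/5}$ into $L^2$, by the Hardy--Littlewood--Sobolev inequality. Thus
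$$
\int\mu\la v\ra^3|\mathcal B|^2\le C\|q\|_*^2,\qquad\|q\|_*:=\|q\la v\ra^{-1}\|_{L^1}+\|q\la v\ra^{-3}\|_{L^{6/5}},
$$
and so $|A_2|\le C\sqrt{KJ_K}\,\|q\|_*$. Next,
$$
\Theta(h)=\theta(h-1)+(1-\theta)\int_1^h\frac{s-1}{s+K}\,ds,\qquad h-1=2u_0+u_0^2 .
$$
By \eqref{cost}, $|q|\le\theta\mu(2|u_0|+u_0^2)+C\mu u_K^2$. We use Lemma \ref{lem:hardy}, the bound $S_K\le H$, and the inequality $\|\cdot\|_{L^{6/5}}\le\|\cdot\|_{L^1}^{3/4}\|\cdot\|_{L^3}^{1/4}$. They give
$$\|\mu u_K^2\|_*\le C\sqrt{HJ_K},\qquad\|\mu u_0^2\|_*\le C\sqrt{HJ_0}.$$
By H\"older's inequality and Lemma \ref{lem:hardy}, we also have $\|\mu u_0\|_*\le C\sqrt{J_0}$. Altogether
$$|A_2|\le C\sqrt{\theta I\,J_K}+C\sqrt{KH}\,J_K,$$
and the lemma follows if $\delta_0$ is small.
\end{proof}

We shall also use the following identities, valid for $\alpha>0$:
\be\label{layer}
\frac12W_R(f)=\int_0^\infty N_f(\max(r,R))\,r\,dr,\qquad\int_0^\infty N\big(0,\alpha(r^3+6t)^{1/3}\big)\,r\,dr=\alpha^{-2}E(\alpha^3t).
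\ee

\begin{proof}[Proof of Theorem \ref{thm:decay}-(i)]
In this proof $C$ and $c$ depend only on $\bar H$, while $C_\eps$ and $c_\eps$ may also depend on $\eps$. We may assume that $\eps$ is small. Fix $t$, and set
$$t_*=(1-\eps)t,\qquad\bar E=E((1-\eps)^5t).$$
Up to renaming $\eps$, it suffices to show that $H(t)\le(1+C\eps)\bar E+e^{-c_\eps t^{2/3}}$ when $t\ge T$ and $\bar E\le\delta$.

\smallskip\noindent{\it Step 1: the tails.}
If $|v|^3\ge6(1-\eps)^4t$, then $|v|^3-6(1-\eps)^5t\ge\eps t$. Hence \eqref{U} and \eqref{layer} give, for all $\tau\ge t_*$ and $R\ge C_\eps$,
\be\label{T}
N(\tau,R)\le C_\eps t^{-2/3}\bar E+e^{-c_\eps R^2},\qquad\frac12W_R(f(\tau))\le(1+C\eps)\bar E+e^{-c_\eps R^2}.
\ee
In the next two steps we prove the following claim.

\smallskip
\emph{There are $\kappa\in]0,1[$, depending only on $\bar H$, and $\eta_0,c_1,C_1>0$, depending only on $\bar H$ and $\eps$, such that, if $s\ge t_*$, $H(s)\le\eta\le\eta_0$ and $\ell:=\log(1/\eta)\le c_1t^{2/3}$, then}
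\be\label{gain}
H(s+C_1\ell^{3/2})\le(1+C\eps)\bar E+\eta^{1+\kappa}.
\ee

\smallskip\noindent{\it Step 2: a time at which $H_K$ is much smaller than $\eta$.}
Let $\rho=(5\ell/2)^{1/2}$ and $R=A\ell^{1/2}$. Here $A=A(\eps,\bar H)\ge2$ is so large that $e^{-c_\eps R^2}\le\eta^2$ and $N_\mu(R)\le\eta^2$. Set $n=C_\eps t^{-2/3}\bar E+2\eta^2$, with the constant of \eqref{T}. If $c_1$ is small, then
\be\label{n}
N(\tau,R)+N_\mu(R)\le n\quad(\tau\ge t_*),\qquad R^2n\le\eps^3\bar E+2R^2\eta^2 .
\ee
By Proposition \ref{prop:id}, there is $s_0\in[s+R^3,s+R^3+1]$ with $D(s_0)\le\eta$. Then $I(f(s_0))\le C\eta$, by Corollary \ref{cor:small}.

We apply \eqref{U} between the times $s$ and $s_0$, with $1/10$ in place of $\eps$. Since $e^{-\rho^2/2}=\eta^{5/4}$, we get
$$
N(s_0,\rho)\le2N(s,R)+2\eta^{1+2\kappa}\le2n+2\eta^{1+2\kappa}
$$
for some $\kappa=\kappa(\bar H)\in]0,1/8]$. With \eqref{T} and \eqref{n}, this gives
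$$
\tfrac12W_\rho(f(s_0))\le\tfrac12R^2N(s_0,\rho)+\tfrac12W_R(f(s_0))\le(1+C\eps)\bar E+C_\eps\ell\,\eta^{1+2\kappa}.
$$
Define $K_0$ by $1+K_0=\eta^{-1/2}$. In \eqref{init} we then have $\theta(I+e^{\rho^2/2}I^2)\le C\eta^{5/4}$ and $N_\mu(\rho)\le C\rho\,\eta^{5/4}$. If $\eta_0$ is small, then $\rho\ge1/\eps$, and
\be\label{start}
H_{K_0}(f(s_0))\le(1+C\eps)\bar E+C_\eps\ell^3\eta^{1+2\kappa}.
\ee

\smallskip\noindent{\it Step 3: lowering $K$.}
Define $K(\tau)$ by
$$\theta(\tau)=\frac1{1+K(\tau)}=\eta^{1/2}e^{\eps^2(\tau-s_0)/R},$$
up to the time $s_1$ at which $\theta(s_1)=\eps$. Then $s_1-s_0\le\eps^{-2}R^3$. On $[s_0,s_1]$ we have $K\ge1$, $KH\le\eta^{1/2}\le\delta_0$ and $\dot K=-\eps^2(1+K)/R$.

By \eqref{chain}, Lemma \ref{lem:prod}, Corollary \ref{cor:small} and \eqref{cost}, there is an absolute constant $C_2$ such that
$$
\frac d{d\tau}H_K\le-cJ_K+C_2\theta(D+\eta^2)+\frac{C\eps^2}RS_K .
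$$
By Proposition \ref{prop:id} and \eqref{back},
$$
\frac d{d\tau}(\theta H)\le-\theta D+\dot\theta H_K+\frac{C\eps^2}RS_K .
$$
By Lemma \ref{lem:hardy} and \eqref{n}, $J_K\ge c(S_K-n)/R$. As $\eps$ is small, the functional $\mathcal F=H_K+C_2\theta H$ therefore satisfies
$$
\dot{\mathcal F}+\frac cRS_K\le C_2\dot\theta\,\mathcal F+C\eta^2+\frac{Cn}R .
$$
Since $\int_{s_0}^{s_1}\dot\theta\le\eps$, Gronwall's lemma gives, for $\tau\in[s_0,s_1]$,
$$
\mathcal F(\tau)+\frac cR\int_{s_0}^\tau S_K\le e^{C_2\eps}\Big(H_{K_0}(f(s_0))+C_2\eta^{3/2}+C\eps^{-2}(R^3\eta^2+R^2n)\Big)=:\mathcal M .
$$
By \eqref{start} and \eqref{n}, $\mathcal M\le(1+C\eps)\bar E+C_\eps\ell^3\eta^{1+2\kappa}$.

The time interval on which $\eps/2\le\theta\le\eps$ has length $\eps^{-2}R\log2$. It thus contains a time $\tau$ at which $S_K\le C\eps^2\mathcal M$. At this time, \eqref{back} gives
$$H(\tau)\le\mathcal F(\tau)+C\eps^{-1}S_K\le(1+C\eps)\mathcal M.$$
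Since $H$ is nonincreasing and $s_1-s\le C_\eps\ell^{3/2}$, we obtain \eqref{gain} for $\eta_0$ small. The claim clearly remains true if $c_1$ or $\eta_0$ is decreased.

\smallskip\noindent{\it Step 4: iteration.}
Choose $s\in[t_*,t_*+\eps t/2]$ with $D(s)\le2\bar H/(\eps t)$. We use \eqref{trunc}, \eqref{T}, and \eqref{init} with $K=0$. For all $\rho,R\ge C_\eps$, they give
$$
I(f(s))\le\frac{C_\eps R^3}t+C\big(\bar E+e^{-c_\eps R^2}\big)^2,\qquad
H(s)\le C_\rho\big(I+I^2\big)(f(s))+C\big(\bar E+e^{-c_\eps\rho^2}\big).
$$
Choosing successively $\rho$, $R$, $T$ large and $\delta$ small, we get $H(s)\le\eta_0$. We may also assume that
$$
\eta_*:=\max\big(\bar E^{1/(1+\kappa/2)},\,e^{-c_1t^{2/3}}\big)\le\eta_0 .
$$
For $\eta_*\le\eta\le\eta_0$ the claim applies. The right-hand side of \eqref{gain} is then at most $C\eta^{1+\kappa/2}\le\eta^{1+\kappa/4}$, if $\eta_0$ has been chosen small. We iterate the claim until $H\le\eta_*$, and we apply it once more with $\eta=\eta_*$.

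Along the iteration $\ell$ grows geometrically. The total time used is therefore at most
$$C_\eps\log(1/\eta_*)^{3/2}\le C_\eps c_1^{3/2}t,$$
where $C_\eps$ does not depend on $c_1$. This is at most $\eps t/2$ if $c_1$ is small. Consequently
$$
H(t)\le(1+C\eps)\bar E+\bar E^{(1+\kappa)/(1+\kappa/2)}+e^{-c_1t^{2/3}} .
$$
The middle term is at most $\eps\bar E$ if $\delta$ is small, which completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:decay}-(ii) and (iii)]
Let $\eps\le1/2$ and $\rho=(\eps t)^{1/3}$, with $t$ large. We use \eqref{young} with $s=(1-\eps)|v|^2/2$ for $|v|>\rho$, and $\psi\ge0$ elsewhere. This gives
$$H(t)\ge\frac{1-\eps}2W_\rho(f(t))-e^{-c_\eps t^{2/3}}.$$
By \eqref{Low} and \eqref{layer},
$$
\frac12W_\rho(f(t))\ge\frac{1-\eps}{(1+\eps)^2}E\big((1+\eps)^4t\big)-e^{-c_\eps t^{2/3}} .
$$
Renaming $\eps$, we obtain (ii).

For (iii), take $\rho^3=B_0(1+t)$ in Lemma \ref{lem:light}. Since $N_\mu(\rho)\ge e^{-\rho^2/2}$, we have $\|f(t)-\mu\|_{L^1}\ge\frac12e^{-\rho^2/2}$. Pinsker's inequality gives $H(t)\ge\frac18e^{-\rho^2}$.
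\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:rates}]
Since $H(t)\le\bar H$, Theorem \ref{thm:decay}-(i) implies that $H(t)\le CE(t/2)+Ce^{-ct^{2/3}}$ for all $t\ge0$. Moreover
$$
\tfrac12N_{f_0}\big((6t+1)^{1/3}\big)\le E(t)\le\tfrac12W_{(6t)^{1/3}}(f_0).
$$
With Theorem \ref{thm:decay}, this gives the convergence, the bound in (a), and the statements (c) and (d). For (c), one lets $\eps\to0$ after taking logarithms.

The equivalence in (a) follows from Theorem \ref{thm:decay}-(i), (ii) and from the identity
$$\int_0^\infty t^{(\ell-5)/3}E(t)\,dt=c_\ell\int f_0|v|^\ell dv,\qquad0<c_\ell<\infty.$$
In case (b), \eqref{layer} gives
$$
E(t)\sim A\,(6t)^{-(\ell-2)/3}\int_0^\infty(1+r^3)^{-\ell/3}\,r\,dr=\frac A3\,\mathrm B\Big(\frac23,\frac{\ell-2}3\Big)(6t)^{-(\ell-2)/3},
$$
and we let $\eps\to0$ in Theorem \ref{thm:decay}.
\end{proof}

\end{document}
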